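\documentclass[11pt,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,d\varpi}

\title{Self-similar Cooling of Granular Gases\\ with Arbitrary Inelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spatially homogeneous Boltzmann equation for inelastic hard spheres, with a collision frequency that may be multiplied by a negative power of the energy. In dimension three and for every restitution coefficient $e\in[0,1)$, we prove that the isotropic self-similar profile is unique and attracts every isotropic solution of finite energy, with a rate. This proves the Ernst--Brito conjecture for isotropic hard spheres without any weak inelasticity assumption, and gives the exact asymptotics of the energy. The proof rests on a comparison principle for the nonlinear equation in suitable variables. We also prove Haff's law and its anomalous versions for all measures of finite energy, in any dimension and without symmetry.
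\end{abstract}

\section{Introduction}

The grains of a granular gas lose kinetic energy each time they collide, so that a gas left to itself comes to rest. Haff \cite{Haff} predicted that the energy of inelastic hard spheres decays like $t^{-2}$. Ernst and Brito \cite{EB} conjectured that the rescaled velocity distribution forgets its initial value and approaches a single profile. We address both predictions, for ordinary gases and for the \emph{anomalous} gases studied by Rey \cite{Rey}, which collide more often as they cool and may freeze in finite time.

Two grains with velocities $v,v_*\in\mathbb R^d$, relative velocity $u=v-v_*$ and impact direction $\omega$ leave with velocities
\[
v'=v-\tfrac{1+e}2(u\cdot\omega)\omega,\qquad v_*'=v_*+\tfrac{1+e}2(u\cdot\omega)\omega ,
\]
where $e\in[0,1)$ is the \emph{restitution coefficient}. Write $m_k(f)=\int|v|^k\,df$ and $\E(f)=m_2(f)$. Given $a\ge0$, the equation is
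\begin{equation}\label{homo}
\partial_tf=\E(f)^{-a}\,Q_e(f,f),\qquad f(0)=f_{in},
\end{equation}
where
\[
\langle Q_e(f,f),\psi\rangle=\frac12\iiint|u|\,b(\widehat u\cdot\omega)\,(\psi'+\psi_*'-\psi-\psi_*)\,d\omega\,df\,df_* .
\]
The cross section $b\geq0$ has mass one on the sphere. Physical hard spheres correspond to
\begin{equation}\label{HS}
d=3,\qquad b(x)=|x|/2\pi ,
\end{equation}
which is the constant cross section in the parametrization by the collision sphere. Mass and momentum are conserved, while
\begin{equation}\label{energy}
\frac{d\E}{dt}=-b_e\,\E^{-a}\iint|u|^3df\,df_*,\qquad b_e=\frac{1-e^2}4\int(\widehat u\cdot\omega)^2\,b\,d\omega .
\end{equation}

Jensen's inequality turns \eqref{energy} into an upper bound on $\E$. The lower bound is harder. For $a=0$, Mischler and Mouhot \cite{MM06} proved it for data in $L^p$, $p>1$, and constructed self-similar profiles. Alonso and Lods treated variable restitution coefficients in \cite{AL10}. In \cite{AL13} they removed the $L^p$ assumption when $e$ is close to $1$. For a general constant $e$, their entropy method gives an algebraic bound without the sharp exponent. Measure solutions of a one-dimensional model are treated in \cite{ABCL}. Rey \cite[Theorem 1.1]{Rey} obtained the cooling law for all $a\ge0$ and data in $L^1_3\cap L^p$, and raised the question of removing the $L^p$ assumption.

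Uniqueness and attractiveness of the profile are known for Maxwell molecules \cite{BCT}. For other interactions, the results known to us are perturbative. Mischler and Mouhot \cite{MM09} treat hard spheres with $e$ close to $1$, the threshold for attractiveness depending on the datum, and \cite[Theorem 1.2]{Rey} transfers this to $a>0$. Alonso, Bagland, Ca\~nizo, Lods and Throm \cite{ABCLT} treat one-dimensional kernels close to the Maxwellian one. Whether hard sphere profiles bifurcate as $e$ decreases is left open in \cite{MM09}.

\subsection{Functional Framework and Main Results}

Throughout, $f_{in}$ is a probability measure with zero momentum and energy $1$.

\begin{definition}
A \emph{solution} is a weakly continuous family of probability measures $f(t)$, $0\le t<T_c$, with $m_3(f)\in L^1_{loc}([0,T_c))$ and positive energy, which satisfies \eqref{homo} against continuous test functions of at most quadratic growth. We take it maximal: either $T_c=\infty$, or $\E(f)(t)\to0$ as $t\to T_c$.
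\end{definition}

We refer to \cite{MMR} for the Cauchy theory. Our results apply to every solution. For $a\neq1/2$ we set $\alpha=1/(2a-1)$.

\begin{theorem}\label{thmCool}
Let $d\ge2$, $e\in[0,1)$, $a\ge0$, let $b$ be any cross section, and set $m=m_1(f_{in})$. With implicit constants depending only on $a$, $b_e$ and $m$, every solution satisfies:
\begin{enumerate}[label=(\roman*)]
\item \emph{sub-critical case:} if $a<1/2$, then $T_c=\infty$ and $\E(f)(t)\asymp(1+t)^{2\alpha}$;
\item \emph{critical case:} if $a=1/2$, then $T_c=\infty$ and $m^2\exp(-4t)\le\E(f)(t)\le\exp(-2\sqrt2\,b_et)$;
\item \emph{super-critical case:} if $a>1/2$, then $T_c<\infty$ and $\E(f)(t)\asymp(T_c-t)^{2\alpha}$.
\end{enumerate}
\end{theorem}

Our main result identifies the limit. A \emph{profile} is a probability measure $G\ne\delta_0$ with finite third moment such that $Q_e(G,G)=\nabla\cdot(vG)$. \emph{Isotropic} means invariant under rotations.

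\begin{theorem}\label{thmMain}
Assume \eqref{HS}, and let $e\in[0,1)$ and $a\geq0$ be arbitrary.
\begin{enumerate}[label=(\roman*)]
\item There is exactly one isotropic profile $G_e$. We set $k_e=\E(G_e)^{-1/2}$.
\item There is $\delta=\delta(e,a)>0$ such that every isotropic solution satisfies $\E(f)=\E_*\,(1+O(\E_*^\delta))$ as $t\to T_c$, where
\[
\E_*(t)=\begin{cases}
\big((1-2a)\,k_e\,t\big)^{2\alpha}&\text{if }a<1/2,\\
C_f\exp(-2k_e\,t)&\text{if }a=1/2,\text{ for some }C_f>0,\\
\big((2a-1)\,k_e\,(T_c-t)\big)^{2\alpha}&\text{if }a>1/2.
\end{cases}
\]
\item Let $F(t,v)=V(t)^3G_e(V(t)v)$ be the self-similar solution with energy $\E_*(t)$. Then, in total variation,
\[
\|f(t)-F(t)\|_{TV}=O\big(\E_*(t)^\delta\big)\qquad\text{as }t\to T_c .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thmMain} needs no smallness of $1-e$ and no regularity of the datum. It does need isotropy, and $\delta$ is not optimal. For $e$ close to $1$, \cite{MM09} also covers anisotropic data and gives a better rate.
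\end{remark}

The idea is to trap $f$ between two time translates of the self-similar solution, as is classical for nonlinear diffusions \cite{FK}. This requires an order preserved by the flow. The comparison principle of Gamba, Panferov and Villani \cite{GPV} concerns the linear equation in which one argument of the collision operator is frozen. We compare two solutions of the nonlinear equation, essentially through their Newtonian potentials. Two corrections are used. We add a drift proportional to the mean speed, and for $e>1/2$ we add to the potential a small multiple of the distribution function of the speed.

\subsection{Plan of the Paper}

Section \ref{secCool} contains the short proof of Theorem \ref{thmCool}, and Section \ref{secMain} that of Theorem \ref{thmMain}. Subsections \ref{subVar} and \ref{subPre} introduce the variables and the a priori bounds. Subsections \ref{subKer} and \ref{subSign} estimate an explicit kernel. The comparison principle follows in Subsection \ref{subComp}, and convergence in Subsection \ref{subConv}. The Appendix states the existence theorem that we use.

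\section{Proof of Theorem \ref{thmCool}}\label{secCool}

In the time $t'=\int_0^t\E^{-a}$, the measure $f$ solves \eqref{homo} with $a=0$. Conservation of momentum gives
\[
|v'|+|v_*'|-|v|-|v_*|\ge|v+v_*|-|v|-|v_*|\ge-2\min(|v|,|v_*|).
\]
Since $|u|\le2\max(|v|,|v_*|)$, the mean speed obeys the closed inequality $dm_1/dt'\ge-2m_1^2$. On the other hand, \eqref{energy} and Jensen's inequality give $d\E/dt'\le-b_e(2\E)^{3/2}$. Hence
\begin{equation}\label{haff}
\frac m{1+2mt'}\le m_1(f)\le\E(f)^{1/2}\le\frac1{1+\sqrt2\,b_et'} .
\end{equation}
The time $t'$ runs over $[0,\infty)$. This follows from $t'\ge t$ if $T_c=\infty$, and from the lower bound otherwise.

We now integrate $dt=\E^a\,dt'$. For $a<1/2$ we get $1+t\asymp(1+t')^{1-2a}$, and for $a>1/2$ we get $T_c-t\asymp(1+t')^{1-2a}$. For $a=1/2$,
\[
\tfrac12\log(1+2mt')\le t\le(\sqrt2\,b_e)^{-1}\log(1+\sqrt2\,b_et').
\]
Substituting in \eqref{haff} proves the theorem.\qed

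\section{Proof of Theorem \ref{thmMain}}\label{secMain}

We assume \eqref{HS}, and take $a=0$ until the last step. All measures are isotropic, and we identify them with the law of the speed on $[0,\infty)$. We denote by $D_Vf$ the image of $f$ under $v\mapsto Vv$, and set
\[
\beta=\frac{1+e}2,\qquad\gamma=1-\beta\in(0,\tfrac12],\qquad\kappa=\frac\gamma\beta,\qquad\mu=1+2\kappa,\qquad c=\frac34\beta\gamma .
\]
Thus $1/\beta=1+\kappa$, $\beta\mu=1+\gamma$, $\beta^2\mu=1-\gamma^2$ and $b_e=\beta\gamma/2$.

\subsection{Nonlinear Self-similar Variables}\label{subVar}

As in \cite{Rey}, the scaling depends on the solution. Ours is driven by the mean speed, and compensates only part of the cooling. Let
\[
\Lambda(t)=\exp\Big(c\int_0^tm_1(f)\Big),\qquad\tau(t)=\int_0^t\Lambda^{-1},\qquad g(\tau)=D_{\Lambda(t)}f(t).
\]
Since $Q_e(D_Vf,D_Vf)=V\,D_VQ_e(f,f)$, we have
\begin{equation}\label{drift}
\partial_\tau g+c\,m_1(g)\,\nabla\cdot(vg)=Q_e(g,g).
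\end{equation}
If $g$ solves \eqref{drift}, so does $\tau\mapsto D_Tg(T\tau)$ for any $T>0$.

The mean of $|u|^3$ over two spheres of radii $r\ge s$ is
\[
r^3+2rs^2+\frac{s^4}{5r}=\frac85(r^2s+rs^2)+\frac{(r-s)^2(5r^2+2rs+s^2)}{5r}.
\]
So $\iint|u|^3dg\,dg_*\ge\frac{16}5m_1m_2$, and
\[
\frac d{d\tau}m_2(g)=\frac32\beta\gamma\,m_1m_2-\frac{\beta\gamma}2\iint|u|^3dg\,dg_*\le-\frac{\beta\gamma}{32}(2m_2)^{3/2}.
\]
Using also $d\log\Lambda/d\tau=c\,m_1(g)$, we find a constant $C_e$, depending only on $e$, such that
\begin{equation}\label{gcool}
m_2(g(\tau))\le C_e^2(1+\tau)^{-2},\qquad\tau\le t\le(1+\tau)^{1+C_e}.
\end{equation}
Let $G$ be the profile of Theorem \ref{thmMM}. Its energy balance reads $2m_2=\frac{\beta\gamma}2\iint|u|^3$, so $\zeta:=1-c\,m_1(G)\ge1/16$. Therefore
\[
\Gamma(\tau)=D_{1/(\zeta\tau)}G,\qquad\tau>0,
\]
is a solution to \eqref{drift}.

\subsection{Preliminary Results}\label{subPre}

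Let $v,v_*$ be independent and uniform on the spheres of radii $r,s$. For a function $\psi$ of the speed, let $K_\psi(r,s)$ be the mean of $|u|\int b\,(\psi'+\psi_*'-\psi-\psi_*)\,d\omega$. Then $\langle Q_e(f,f),\psi\rangle=\frac12\iint K_\psi\,df\,df_*$. The mean of $|u|$ is
\[
\lambda(r,s)=\max(r,s)+\frac{\min(r,s)^2}{3\max(r,s)},
\]
which is convex and nondecreasing in $r$.

Under \eqref{HS}, $v'=v-\frac\beta2(u-|u|n)$ and $v'_*=v_*+\frac\beta2(u-|u|n)$ with $n$ uniform on $\mathbb S^2$. Newton's theorem bounds the following means:
\begin{equation}\label{newton}
\big\langle|u|/|v'|\big\rangle\le2/\beta,\qquad\big\langle|u|/|v_*'|\big\rangle\le2/\beta,\qquad\big\langle(r+s)/|u|\big\rangle\le2 .
\end{equation}

We next compute the law of the outgoing speed for $r,s>0$. The result is the classical Wigner--Wilkins kernel for elastic spheres of mass ratio $\mu$; see \cite{MP} for the link between inelasticity and mass ratio. Put
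\[
p=\beta s-\gamma r,\qquad q=\beta s+\gamma r,\qquad\sigma=\sqrt{s^2+\mu(r^2-R^2)} .
\]
The components $\xi=v\cdot\omega$ and $\xi_*=v_*\cdot\omega$ are uniform on $[-r,r]$ and $[-s,s]$. The collision rate is $2|\xi-\xi_*|$, and $|v'|^2=r^2-\xi^2+(\gamma\xi+\beta\xi_*)^2$. The largest value $M$ of $|v'|$ is nondecreasing in $s$. It equals $\sqrt{r^2+s^2/\mu}$ if $\gamma s<(1+\gamma)r$, and $q$ otherwise.

By symmetry we may restrict to $\xi>\xi_*$ and use the variables $k=\beta(\xi-\xi_*)$ and $R=|v'|$. Then $R^2=r^2-2k\xi+k^2$ and $(\xi-\xi_*)\,d\xi\,d\xi_*=\beta^{-2}R\,dR\,dk$. The constraints become $|r-R|<k<r+R$ and $|\sigma-s|<\mu k<\sigma+s$. The set of admissible $k$ has length
\[
\ell=\begin{cases}
2\min(r,R)\,\one_{p>0}&\text{in zone I}=\{R<|p|\},\\
(s+\sigma)/\mu-|r-R|&\text{in zone II}=\{|p|<R<q\},\\
2\min(s,\sigma)/\mu&\text{in zone III}=\{q<R<M\},
\end{cases}
\]
and $\ell=0$ for $R>M$. A star on $p,q,\sigma,M,\ell$ or on a zone means that $r$ and $s$ are exchanged. We obtain
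\begin{equation}\label{K}
rsK_\psi(r,s)=\beta^{-2}\int_0^\infty(\ell+\ell_*)\,\psi(R)\,R\,dR-rs\lambda\,\big(\psi(r)+\psi(s)\big).
\end{equation}

\begin{lemma}\label{lemApriori}
For $t\ge1$ and every integer $k\geq 1$, $m_k(f)\le C_k\,\E(f)^{k/2}$. Moreover $f(t)=f^0+f^1$ with $f^0,f^1\geq0$, where $f^0$ has mass at most $Ct^{-1/2}$, $\int|v|^{-1}df^1\le4t$, and the speed density of $f^1$ has variation at most $Ct$ on $\mathbb R$.
\end{lemma}

\begin{proof}
The first part is the usual Povzner argument (compare \cite{BGP}). Let $k\ge3$. The function $K_{r^k}$ is continuous, homogeneous, and negative at $(1,0)$. Hence
\[
K_{r^k}\le-\epsilon_k(r^{k+1}+s^{k+1})+C(r^ks+rs^k).
\]
Suppose that $m_k\in L^1_{loc}(0,\infty)$, as is true for $k=3$. Test the equation with $\Psi_n(|v|^2)$, where $\Psi_n(x)=x^{k/2}$ is continued by its tangent for $x>n$. The collision integrand is at most $C(r^{k-1}s^2+r^2s^{k-1})$, uniformly in $n$, so Fatou's lemma gives $m_{k+1}\in L^1_{loc}(0,\infty)$. By induction all moments are finite for $t>0$, and $m_k'\le-\epsilon_km_k^{1+1/k}+Cm_k/t$. Thus $m_k\le C_kt^{-k}$, and we conclude by \eqref{haff}.

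The collision frequency $\nu(r)=\int\lambda(r,s)\,df(s)$ is nondecreasing and at least $m_1(f)$. In Duhamel's formula, let $f^0=\exp(-\int_0^t\nu)f_{in}$, and let $f^1$ be the term containing the gain operator. The first two bounds follow from \eqref{haff} and \eqref{newton}. As a function of $R$, $\ell$ is bounded by $2\min(r,s)$, vanishes for $R>r+s$, and is concave on each of at most five intervals. So $R\ell/(rs)$ has uniformly bounded variation, and this passes to the limit $rs=0$. The damping factors are monotone with values in $[0,1]$, which gives the last bound.
\end{proof}

\subsection{Second Derivative of the Collision Kernel}\label{subKer}

Let $A_R(r,s)=\beta^{-2}\int_0^R\ell\,R'\,dR'$, so that $A_\infty=rs\lambda$. For $R\ne r,s$ define
\[
\Theta_1=-\partial_r^2\big(A_R(r,s)-rs\lambda\one_{r<R}\big),\qquad
\Theta_2=-\partial_r^2\big(A_R(s,r)-rs\lambda\one_{s<R}\big),\qquad\Theta=\Theta_1+\Theta_2 .
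\]
These functions of $(r,s,R)$ are homogeneous of degree one. Inequalities between them are meant away from the zone boundaries.

\begin{lemma}\label{lemTable}
Set $Y=r^2/\sigma+\sigma/\mu$ and $w_\pm=(r\pm\sigma_*)/(1+\gamma)$. Then $\Theta_1=0$ for $R>M$, $\Theta_2=0$ for $R>M_*$, and otherwise
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
\beta^2\Theta_1&R<r&R>r\\\hline
\mathrm{I}&0&2(1+\beta^2)r\\
\mathrm{II}&Y+\gamma^2s/\mu-(1+\beta^2)r&Y+\gamma^2s/\mu+(1+\beta^2)r\\
\mathrm{III}&2\gamma^2s/\mu&2Y\\\hline\hline
\Theta_2&R<s&R>s\\\hline
\mathrm{I}_*&0&2s\\
\mathrm{II}_*&w_+^2/\sigma_*-r-s&w_+^2/\sigma_*-r+s\\
\mathrm{III}_*&\big(4(1+\gamma)^{-2}-2\big)r&(w_+^2+w_-^2)/\sigma_*
\end{array}
\]
For $\psi$ smooth on $[0,\infty)$, and with $\lambda_r=\partial_r\lambda$,
\begin{equation}\label{second}
\partial_r^2(rsK_\psi)=\int_0^\infty\Theta\,\psi'(R)\,dR-2rs\lambda_r\,\psi'(r)-s\lambda\,(r\psi)''.
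\end{equation}
\end{lemma}

\begin{proof}
At $R=|p|$ we have $\sigma=r+s-p$, and at $R=q$ we have $\sigma=|(1+\gamma)r-\gamma s|$. Integrating $R\,\partial_r\ell$ shows that $\beta^2\partial_rA_R$ equals
\begin{align*}
&(R^2-r^2)_+&&\text{in I},\\
&(R^2-r^2)_++\tfrac r\mu(r+s-p-\sigma)-\tfrac12(R^2-p^2)&&\text{in II},\\
&-2\gamma^2rs/\mu\ \text{ if }R<r,\qquad\beta^2\partial_r(rs\lambda)-2r\sigma/\mu\ \text{ if }R>r&&\text{in III}.
\end{align*}
Differentiating again, with $\partial_r^2(rs\lambda)=2\min(r,s)$, gives $\Theta_1$.

For $\Theta_2$, the first derivative is the boundary term at $\xi=r$. With $w=r-\xi_*$, the condition $|v_*'|>R$ reads $w_-<w<w_+$. Hence
\begin{equation}\label{firstder}
\partial_r\big(A_R(s,r)-rs\lambda\one_{s<R}\big)=\int_{r-s}^{r+s}|w|\,\big(\one_{w\notin(w_-,w_+)}-\one_{s<R}\big)\,dw .
\end{equation}
The interval $(w_-,w_+)$ contains both points $r\pm s$ in I$_*$, only $r-s$ in II$_*$, and neither in III$_*$. Also $\partial_rw_\pm=\pm w_\pm/\sigma_*$, and $w_-$ has the sign of $R-s$. This gives $\Theta_2$.

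The first derivatives above are continuous across all boundaries, including $r=R$, and have at worst square root singularities. So no Dirac mass appears on differentiating them. Finally, we may truncate $\psi$ beyond $r+s$ and write $\psi=-\int\one_{[0,R]}\psi'(R)\,dR$ in \eqref{K}. This gives \eqref{second}.
\end{proof}

From now on we write $d\varpi=R^{-2}dR$, and $\Theta^-$ for the negative part of $\Theta$.

\begin{lemma}\label{lemPoint}
\begin{enumerate}[label=(\alph*)]
\item $\Theta_1\ge4r/\beta$ for $r<R<M$.
\item $\Theta_1$ can be negative only in $\mathrm{II}\cap\{R<r\}$. On that set, $\Theta_1\ge\kappa^2(s/\mu-\gamma r)$ and $\Theta_1\ge\kappa^2p-\rho_1$, where
\[
0\le\rho_1\le\frac{2(R^2-p^2)}{9\beta r},\qquad\int\rho_1\dd\le\frac{2s^3}{3(1+\gamma)^2r^3}.
\]
\item $\Theta_2\ge0$ for $R>s$, and $\Theta_2\ge q_*$ in $\mathrm{II}_*\cap\{R>s\}$. In $\mathrm{II}_*\cap\{R<s\}$, $\Theta_2\ge p_*-\rho_2$, where
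\[
\rho_2=\frac{R^2-p_*^2}{\beta(1+\gamma)^2(r+s)},\qquad\int\rho_2\dd\le2\beta\gamma .
\]
\item In $\mathrm{III}_*$, $\Theta_2\ge0$ if $\gamma\le1/3$. In all cases $\Theta_2\ge-2r/9$ there, and $\int_{\mathrm{III}_*}\Theta_2^-\dd\le1/9$.
\item $\Theta_1\ge-R$ and $\Theta_2\ge-R$.
\item Let $\gamma<1/4$. Then $\Theta_1\ge0$ if $s\ge r/2$ or $R>p_*$, and $\Theta_2\ge0$ if $s\le3r/2$. In particular $\Theta\ge-R$.
\end{enumerate}
The functions $\rho_1,\rho_2$ are extended by zero outside the sets indicated.
\end{lemma}

\begin{proof}
We have $Y\ge2r/\sqrt\mu\ge\beta(2+\gamma^2)r$ and $1+\beta^2=2\beta+\gamma^2$. This gives (a) and the first bound in (b).

At $R=|p|$, the formula for $\Theta_1$ in $\mathrm{II}\cap\{R<r\}$ takes the value $\kappa^2p\,\frac{r+s}{r+s-p}\ge\kappa^2p$. With $y=R^2$,
\[
-\partial_yY=\frac{\sigma^2-\mu r^2}{2\sigma^3}\le\min\Big(\frac1{3\sqrt{3\mu}\,r},\ \frac{(s^2-\mu y)_+}{2\mu^{3/2}r^3}\Big).
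\]
Let $\beta^2\rho_1$ be the integral of the right side from $p^2$ to $R^2$. The pointwise bound follows from $\beta\sqrt{3\mu}\ge3/2$. The integral bound follows from Fubini's theorem and $\int_0^\infty(s^2-\mu y)_+y^{-1/2}dy=4s^3/(3\sqrt\mu)$.

In II$_*$, the inequality $(r+\sigma_*)^2\ge4r\sigma_*$ gives
\begin{equation}\label{amgm}
\Theta_2\ge\big(4(1+\gamma)^{-2}-1\big)r+s\operatorname{sgn}(R-s),
\end{equation}
and the coefficient of $r$ is at least $\beta$. This proves the first part of (c). For $R<s$ we have $\sigma_*\ge r$. At $R=|p_*|$, $\sigma_*$ equals $\sigma_0:=r+s-p_*$, and $\Theta_2=p_*(r+s)/\sigma_0\ge p_*$. From there $\Theta_2$ decreases by at most
\[
\frac{\sigma_0-\sigma_*}{(1+\gamma)^2}\le\frac{\mu(R^2-p_*^2)}{(1+\gamma)^2(\sigma_0+r)}=\rho_2 .
\]
Now $\beta(1+\gamma)^2\ge1$, and II$_*$ has length $2\min(\beta r,\gamma s)\le2\beta\gamma(r+s)$. This completes (c).

In III$_*$, a negative value requires $\gamma>1/3$ and $r<q_*<R<s$. Then $r(1/q_*-1/s)\le\beta/(1+\gamma)\le1/2$, which gives (d).

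For (e), note that $\rho_1\le R-|p|$. Also $\rho_2\le R-|p_*|$, because $\min(s,q_*)\le(r+s)/2$. Zone III$_*$ is covered by (d).

If $\gamma<1/4$, then $\gamma\mu<1/2$, so (b) gives $\Theta_1\geq0$ for $s\ge r/2$. For $s<r/2$ we have $q<p_*$. Finally the coefficient in \eqref{amgm} exceeds $3/2$. This proves (f).
\end{proof}

\begin{lemma}\label{lemInt}
\begin{enumerate}[label=(\alph*)]
\item Let $r,s\le1$, and evaluate $\sigma$ at $R=1$. Set $\mathcal V(r)=\frac{2\sigma}{1-\gamma^2}\big(r^2-\frac{\sigma^2}{3\mu}\big)$ if $\sigma^2>0$, and $\mathcal V(r)=0$ otherwise. Then
\[
\mathcal V'(r)=r\,\Theta_1(r,s,1),\qquad\int_1^\infty\Theta_1\dd\ge\tfrac{15}{16}\mathcal V(r).
\]
\item Let $s\le R\le\beta r$. Then $\int_R^\infty\Theta_2\dd\ge s/(4R)$. If $R\le p_*$, the integral is at least $s/R$.
\item Let $r=1<s$. Then
\begin{gather}
\int_1^\infty\Theta_1\dd+\int_s^\infty\Theta_2\dd\ge\frac{5+\kappa}3+\kappa\Big(1-\frac1s\Big),\label{up}\\
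\int_0^\infty\Theta_1\dd=2+2(1+\kappa)^2(1-J),\qquad J=\int_0^{1/s}\frac{2\,dz}{(1+\mu z^2)^2}.\label{exact}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\sigma^2>0$, then $r^2>2\gamma/(1+\gamma)$. So zone III is not empty and contains $(1,M)$, and the formula for $\mathcal V'$ follows from the table. Put $z=\sigma^2/\mu\le1$ and take $x=\sigma(R)/\sigma(1)$ as variable. Then $\int_1^\infty\Theta_1\dd\ge\frac{2r^2\sigma}{1-\gamma^2}\eta(z)$, where
\[
\eta(z)=\int_0^1\frac{(1+zx^2)\,dx}{(1+z-zx^2)^{3/2}}=1+\frac1{1+z}-\frac{\arctan\sqrt z}{\sqrt z}\ge\frac1{1+z}+\frac z3-\frac{z^2}5 .
\]
The last expression exceeds $\frac{15}{16}(1-z/3)$ by $\frac{(1-2z)^2(15-12z)+z(2-z)}{240(1+z)}\ge0$. We conclude with $r^2(1-z/3)\ge r^2-z/3$.

(b) For $|x|\le s$ put $x'=\gamma x+\beta r$ and $S^2=s^2-x^2+x'^2$. By \eqref{firstder},
\[
\int_R^\infty\Theta_2\dd=\partial_r\int_{-s}^s(r-x)\Big(\frac1R-\frac1S\Big)_+dx=\int_{S>R}\Big(\frac1R-\frac1S+\frac{x'(x'-x)}{S^3}\Big)dx .
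\]
The integrand is nonnegative. The quantity $2sx'(x'-x)-(s-x)S^2$ increases with $x'\ge s$, and equals $x^2(s-x)$ at $x'=s$. So where $x'>R$, we have $x'(x'-x)/S^2\ge(s-x)/2s$, and the integrand is at least $(s-x)/(2sR)$. This applies to all $x>0$, and to all $x>-s$ if $R\le p_*$.

(c) Put $x=s-1$ and $y=1-1/s$, so that $q=1+\beta x\le s$. In zone III we have $\int_R^M\sigma^{-1}d\varpi=\sigma(R)/(\mu RM^2)$. For $x\le1$ this gives
\[
\int_{\mathrm{III}}\Theta_1\dd\ge\frac{1-\gamma x}{\beta q\,(1+\beta x+\beta x^2/2)}\ge\frac{1-x}{\beta q},
\]
and the final bound is trivial for $x>1$. Adding Lemma \ref{lemPoint}(a) on $(1,q)$, we get
\[
\int_1^\infty\Theta_1\dd\ge\frac{4x}q+\frac{1-x}{\beta q}=1+\kappa+(2-\kappa)\frac xq\ge1+\kappa+(2-\kappa)y .
\]
In the same way, on $(s,M_*)\subset\mathrm{III}_*$,
\[
\int_s^\infty\Theta_2\dd\ge\frac2{(1+\gamma)^2\mu sM_*^2}\ge\frac{1+\kappa}{(1+2\kappa)^2}(1-y)^3\ge\frac23(1-\kappa)(1-3y),
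\]
where we used $1-3\kappa+8\kappa^3>0$. The sum is \eqref{up}.

For \eqref{exact}, let $r<s$ and $I=\int_0^\infty A_R\dd=\frac12\iint|\xi-\xi_*|\,|v'|^{-1}d\xi\,d\xi_*$. Then $\int_0^\infty\Theta_1\dd=2-\partial_r^2I$. On the boundary $\xi_*=s$, use the variable $z=\gamma s-(1+\gamma)\xi$, for which $\mu|v'|^2=s^2+\mu r^2-z^2$. This gives
\[
\partial_sI=\frac{2\sqrt\mu\,s}{(1+\gamma)^2}\arctan\frac{\sqrt\mu\,r}s+\frac{2\gamma r}{1-\gamma^2},\qquad-\partial_s\partial_r^2I=\frac{4rs^2}{\beta^2(s^2+\mu r^2)^2}.
\]
By the table, $\int_0^\infty\Theta_1\dd\to2+2/\beta^2$ as $s\to\infty$. Integrating in $s$ yields \eqref{exact}.
\end{proof}

\subsection{Sign of the Kernel}\label{subSign}

For $\psi=1/\max(r,R)$ and $r\ne R$, the right side of \eqref{second} is $-\HH$, where
\[
\HH(r,s,R)=\int_R^\infty\Theta\dd-\frac{2s\lambda_r}r\one_{R<r}.
\]
This function is homogeneous of degree zero. At $r=1$, the quantity $2s\lambda_r$ equals $2s(1-s^2/3)$ if $s\le1$, and $4/3$ if $s\ge1$. Set
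\[
\epsilon=\frac{(1-16\gamma^2)_+}{8(1-\gamma^2)}\le\frac18 .
\]

\begin{proposition}\label{propH}
If $\gamma\ge1/4$, then $\HH+2c\,\one_{R<s}\ge0$.

If $\gamma<1/4$, then $\HH\ge0$ except possibly when $\max(s,\beta r)\le R<r$, where $\HH\ge-\epsilon s/r$. Moreover $\HH\ge3s/(8R)$ when $s\le R\le p_*$.
\end{proposition}

\begin{proof}
For $R>\max(r,s)$ we have $\Theta\ge0$, hence $\HH\ge0$. Four cases remain, and in the first three we take $r=1$. The letters (a)--(f) refer to Lemma \ref{lemPoint}. Note that $2c\ge9/32$ if $\gamma\ge1/4$.

For $s\le r=1$ we have $|p|\le p_*$ and $s\le q\le q_*\le1$, and Lemma \ref{lemInt}(a) gives
\begin{equation}\label{B}
B:=\int_1^\infty\Theta_1\dd-2s\lambda_r\ge\frac{16\gamma^2-1}{8(1-\gamma^2)}\,s+\frac23\Big(1-\frac{15}{16(1+\gamma)^2}\Big)s^3\ge-\epsilon s .
\end{equation}

\emph{Case 1: $s\le R<1$.} Above $\max(s,p_*)$, $\Theta_1$ can be negative only inside II$_*$. There $\Theta\ge q_*-\kappa^2\gamma\ge0$. So $\HH\ge-\epsilon s$ if $R\ge p_*$. If in addition $\gamma<1/4$ and $R\le\beta$, then (f) and Lemma \ref{lemInt}(b) give $\HH\ge s/4-\epsilon s\ge0$.

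Now let $R\le p_*$. By (b),
\[
\int_s^1\Theta_1^-\dd\le\kappa^2\Big(\gamma-\frac s\mu\Big)_+\Big(\frac1{\max(s,\gamma-\beta s)}-\frac1{\gamma+\beta s}\Big)\le2\kappa s .
\]
For $s\le\gamma/(1+\beta)$ the last step follows from $\gamma(\gamma-s/\mu)\le\gamma^2-\beta^2s^2$. For larger $s$ the middle expression is nonincreasing. Since $R\le\beta$, Lemma \ref{lemInt}(b) yields $\HH\ge(1-2\gamma-\epsilon)s/R$, as required in both ranges of $\gamma$.

\emph{Case 2: $R<s\le1$.} Let first $\gamma<1/4$, so that $\Theta_2\ge0$. If $s\le p_*$, then (b) and Lemma \ref{lemInt}(b) give $\HH\ge-\frac18+1-\kappa^2-\frac23>0$. If $s>p_*$, then $s>1/\mu>3/5$ and $\Theta_1\ge0$. On $(s,M_*)$ we have $\Theta_2\ge1$ by \eqref{amgm} and the table, and $M_*^2\ge8s^2/5$. Hence $\HH\ge-\frac18+1-\sqrt{5/8}>0$.

Let now $\gamma\ge1/4$, and put
\[
\Xi=\kappa^2p\,\one_{\mathrm{II}}+p_*\one_{(p_*,s)}+\Theta_2\one_{(s,\infty)},\qquad\text{so that}\quad\HH\ge B+\int_R^\infty(\Xi-\rho_1-\rho_2)\dd .
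\]
We claim that $\int_R^\infty\Xi\dd\ge0$. By (c), $\Xi\ge0$ above $p_*$, so we may assume $R<p_*$. The first term of $\Xi$ contributes at least $-\kappa^2$. If $s\le p_*$, the last term contributes at least $1$. If $s>p_*$, the last two contribute at least $(1-p_*/s)+(q_*/s-1)=2\gamma\ge\kappa^2$. This proves the claim.

Next, $\beta(1+\gamma)^2\ge9/8$ and $s-p_*\le\gamma s(1+s)$, so
\[
\int\rho_2\dd\le\frac89\,\frac{(s-p_*)_+^2}{s(1+s)}\le\frac{16}9\gamma^2s .
\]
With \eqref{B} and (b), we conclude that
\[
\HH\ge\Big(\frac29\gamma^2-\frac18\Big)s+\frac23\Big(1-\frac{31}{16(1+\gamma)^2}\Big)s^3\ge-\frac19-\frac4{25}>-\frac9{32}.
\]

\emph{Case 3: $R<1<s$.} Here $|p_*|\le p$ and $1<q_*\le q$.

Suppose first that $p_*\ge0$ or $p<R$. In the latter case $s<\mu$, so $p_*\ge1-2\kappa\ge-\kappa$ and
\[
\kappa^2p+p_*=\beta(1-\kappa)(1+\kappa+\kappa^2-\kappa s)\ge0 .
\]
In both cases, (b), (c) and (d) give $\Theta\ge-\rho_1-\rho_2$ on $(R,1)$, and $\Theta_2\ge-\kappa-\rho_2$ on $(1,s)$. Also $\int\rho_1\dd\le\frac2{9\beta}(1-p)_+\le\frac49\kappa$. By \eqref{up},
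\[
\HH\ge\frac{1+\kappa}3-2\beta\gamma-\frac49\kappa,\qquad\text{so}\qquad\HH+2c\ge\frac13-\frac19-\frac18>0 .
\]
If $\gamma<1/4$, then $p_*\ge0$ and $\Theta_1\ge0$, so the term $\frac49\kappa$ can be dropped. Then $\HH\ge0$, because $6\beta^2\gamma\le8/9$.

Suppose next that $p_*<0$ and $R\le p$. Then $1/s<\kappa$, and $\Theta_1$ vanishes below $R$. By \eqref{exact} and (c),
\[
\HH\ge\frac23+2(1+\kappa)^2(1-J)-1-2\beta\gamma-\int_{\mathrm{III}_*}\Theta_2^-\dd .
\]
If $\gamma<1/4$, then $\kappa<1/3$ and $J\le2\kappa$. The second term is at least $32/27$ and the last vanishes, so $\HH>0$.

If $\gamma\ge1/4$, we use $\int_0^z2(1+x^2)^{-2}dx\le\frac9{10}+\frac25z$. Indeed, the left side minus $\frac25z$ is largest when $(1+z^2)^2=5$, where it equals $0.890\ldots$ Thus
\[
(1+\kappa)^2(1-J)\ge(1+\kappa)^2\Big(1-\frac9{10\sqrt{1+2\kappa}}-\frac25\kappa\Big)\ge\frac3{10}.
\]
The last step holds because the middle function is log-concave on $[1/3,1]$, with end values $0.301\ldots$ and $0.321\ldots$ Hence $\HH+2c\ge\frac4{15}-\frac18-\frac19>0$.

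\emph{Case 4: $r<R<s$.} By (a) and (e), $\Theta(R')\ge4r-R'$ for $R'>r$ in II$_*$, and $\mathrm{II}_*\subset(q_*-2r,q_*)$. Since $(R'-4r)/R'^2\le1/(16r)$, (d) gives $\HH\ge-\frac18-\frac19>-\frac9{32}$.

If $\gamma<1/4$, then $\Theta\geq0$ above $R$ unless $q_*>\max(R,4r)$. In that event $q_*<\frac43\gamma s<\frac49q$, so the interval $(q_*,q)$ contributes at least $20r/(9q_*)$. On II$_*$ we have $(R'-4r)/R'^2\le1/(R'+2r)\le1/q_*$, so this zone contributes at least $-2r/q_*$. Thus $\HH\ge0$.
\end{proof}

We now absorb the negative part that remains when $\gamma<1/4$.

\begin{proposition}\label{propI}
Let $\gamma<1/4$ and $\theta=1/\gamma$. For $r_0,s,R>0$ with $R\neq r_0,s$,
\[
\mathcal I:=\int_0^{r_0}r^{1+\theta}\Big(\Theta+\theta R\,(\HH+2c\one_{R<s})\Big)dr-R^{2+\theta}s\lambda_r(R,s)\one_{R<r_0}\ge0 .
\]
\end{proposition}

\begin{proof}
By homogeneity we take $R=1$.

\emph{Case $s>1$.} The integrand is nonnegative, because $\Theta\ge-1$, $\HH\ge0$ and $2c\theta\ge9/8$. It suffices to show that its integral over $(0,1)$ is at least $s\lambda_r(1,s)=2/3$. Define
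\[
j(z)=\frac{4z}\beta,\quad z_0^2=1-\frac\beta2\quad\text{if }s\le\frac43;\qquad\quad j(z)=\frac{4z}\beta-1,\quad z_0^2=1-\frac{16\beta}{25}\quad\text{if }s>\frac43 .
\]
Let $z_0<r<1\le R'<r/z_0$. With $s_0=1$ or $4/3$ respectively, $M\ge r\sqrt{1+s_0^2/\mu}\ge r/z_0$, so $\Theta_1\ge4r/\beta$. If $s\le4/3$ and $R'\in\mathrm{II}_*$, then $q_*>1$ forces $r>8/9$, so $\Theta_2\ge0$ by Lemma \ref{lemPoint}(f). Using parts (d) and (e) of that lemma otherwise, we get
\[
\Theta(r,s,R')\ge R'j(r/R')\ge j(r/R')/R'.
\]
Put $P(r)=\int_{z_0}^rzj(z)\,dz$. Since $\HH(r,s,r/z_0)\ge0$, it follows that $r\Theta\ge P'$ and $r^2\HH\ge P$ at $R=1$. The integral over $(z_0,1)$ is therefore at least $\int_{z_0}^1(r^\theta P)'dr=P(1)$. As $j$ is affine and increasing and $z_0\ge3/5$,
\[
P(1)\ge\tfrac12(1-z_0^2)\,j(4/5)\ge\tfrac{88}{125}>\tfrac23 .
\]

\emph{Case $s<1$.} The integrand is nonnegative on $(0,1)$. By Lemma \ref{lemInt}(a), its integral there is at least
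\[
\frac{15}{16}\int_0^1\big(r^\theta\mathcal V'+\theta r^{1+\theta}\mathcal V\big)dr\ge\frac{15}{16}\,\frac\theta{\theta+2}\int_0^1(r^{2+\theta}\mathcal V)'dr=\frac{15\,\mathcal V(1)}{16(1+2\gamma)} .
\]
Subtracting $s\lambda_r(1,s)=s(1-s^2/3)$ leaves at least $\frac{2s}{3(1-\gamma^2)}\big(\frac{15}{8(1+2\gamma)}-1\big)$.

Let $r_1=(1+\gamma s)/\beta<5/3$, the value of $r$ at which $p_*=1$. On $(1,r_1)$ we have $\Theta\ge0$ and $\HH\ge-\epsilon sr^{-1}\one_{r\le1/\beta}$. This costs at most
\[
\epsilon s\,\theta\int_1^{1/\beta}r^\theta dr\le\epsilon s\,\frac{\beta^{-\theta}-1}\beta\le\epsilon s\cdot\frac43\Big(\frac{256}{81}-1\Big)\le3\epsilon s .
\]
So for $1<r_0\le r_1$,
\[
\mathcal I\ge\frac{s\,(5-50\gamma+144\gamma^2+288\gamma^3)}{24(1+2\gamma)(1-\gamma^2)}>0,
\]
since $5-50\gamma+144\gamma^2$ has negative discriminant.

It remains to show that the integral over $(r_1,r_0)$ is nonnegative. There $\Theta_2=2s$ and $\HH\ge3s/8$, so Lemma \ref{lemPoint}(b) gives
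\[
\Theta+\theta\HH\ge\tfrac38\theta s-\kappa^2\one_{|\gamma r-1|<\beta s}.
\]
This is positive if $s\ge1/10$. If $s<1/10$, the negative term matters only when $r_0>18/5>2r_1$, and it costs at most $2\kappa s\,r_0^{1+\theta}\le\frac23s\,r_0^{1+\theta}$. The positive term then contributes at least $\frac14(1-2^{-6})s\,r_0^{2+\theta}$, which is larger.
\end{proof}

\subsection{A Comparison Principle}\label{subComp}

Let $\theta=1/\gamma$ if $\gamma<1/4$, and $\theta=\infty$ otherwise. Define
\[
\phi_R(r)=\frac1{\max(r,R)}+\frac{\one_{r\le R}}{\theta R},\qquad\T\psi(r)=-\theta r^{-1-\theta}\int_0^rx^{1+\theta}(x\psi)''dx ,
\]
with $\T\psi=-r(r\psi)''$ when $\theta=\infty$. For $\chi\in C_c^\infty(0,\infty)$, the function $\psi_\chi=\int\chi(R)\phi_R\,dR$ satisfies $\T\psi_\chi=\chi$ and $r\psi_\chi'=\psi_{R\chi'}$.

Let $h$ be a signed measure with zero mass and finite moments. Set
\[
U_h(R)=\int\frac{dh(r)}{\max(r,R)},\qquad W_h(R)=\int\phi_R\,dh=U_h-\frac R\theta\,U_h' .
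\]
Both are bounded in absolute value by $2R^{-1}|h|((R,\infty))$. For finite $\theta$ we have $U_h(R)=\theta R^\theta\int_R^\infty W_h\,r^{-1-\theta}dr$. Taylor's formula for $r\psi$ and Fubini's theorem then give
\begin{gather}
\int\psi\,dh=-\int(R\psi)''\,R\,U_h\,dR=\int\T\psi\;W_h\,dR,\label{dual}\\
\int(U_h)_+R\,dR\le\int(W_h)_+R\,dR.\label{UW}
\end{gather}
Here $\psi$ is any continuous function for which $(r\psi)''$ is a polynomially bounded function.

\begin{lemma}\label{lemPos}
Fix $s>0$. For $\psi$ smooth on $[0,\infty)$, put
\[
\widetilde K_\psi(r)=K_\psi(r,s)+c\,rs\,\psi'(s),\qquad\mathcal K_s\psi=\T\widetilde K_\psi+\lambda(\cdot,s)\,\T\psi .
\]
If $\T\psi\ge0$, then $\mathcal K_s\psi\ge0$.
\end{lemma}

\begin{proof}
Let $\chi=\T\psi$ and $X(r)=\int_0^r\chi$. Then $-r^2\psi'=X+r\chi/\theta$, and \eqref{second} becomes
\begin{align*}
-s\,(r\widetilde K_\psi)''={}&\int_0^\infty\Big(\frac\Theta{\theta R}+\HH+2c\one_{R<s}\Big)\chi(R)\,dR\\
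&+\frac{2cs}\theta\chi(s)-\frac{2s\lambda_r}\theta\chi(r)+s\lambda\,(r\psi)''.
\end{align*}
If $\theta=\infty$, this says that $s\,\mathcal K_s\psi=r\int(\HH+2c\one_{R<s})\chi\,dR$, and Proposition \ref{propH} applies. Otherwise, multiply by $\theta r^{1+\theta}$ and integrate over $(0,r_0)$. In the last term, use $\theta r^{1+\theta}(r\psi)''=-(r^{1+\theta}\chi)'$ and integrate by parts. We obtain
\[
s\,\mathcal K_s\psi(r_0)=r_0^{-1-\theta}\int_0^\infty\mathcal I\,\chi(R)\,\frac{dR}R+\frac{2c\,r_0s}{\theta+2}\chi(s),
\]
which is nonnegative by Proposition \ref{propI}.
\end{proof}

\begin{proposition}\label{propComp}
Let $g_1,g_2$ be isotropic solutions to \eqref{drift} on $[0,\infty)$ with all moments locally bounded. Put $W=W_{g_1-g_2}$, $N_j=\int W_+R^jdR$ and $\bar g=(g_1+g_2)/2$. Then, with $C$ depending only on $e$,
\begin{equation}\label{N}
N_1'\le C\big(m_1(\bar g)N_1+N_2\big),\qquad N_2'\le C\big(m_2(\bar g)N_1+m_1(\bar g)N_2\big).
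\end{equation}
In particular, if $\int\phi_R\,dg_1\le\int\phi_R\,dg_2$ for all $R$ at time $0$, the same holds at all later times.
\end{proposition}

\begin{proof}
\emph{Step 1: two weights.} Let $\Psi(v)=\psi(|v|)$ satisfy $\Psi(0)=0$, $|\nabla\Psi|\le C$ and $|\nabla^2\Psi|\le C/|v|$. From $v'=v-\frac\beta2(u-|u|n)$ we get
\[
\big|\Delta_v\big(|u|\Psi(v')\big)\big|\le C\Big(1+\frac{r+s}{|u|}+\frac{|u|}{|v'|}\Big),
\]
and likewise for $v_*'$. By \eqref{newton}, the gain part of $K_\psi$ has bounded Laplacian in $v$. For $\psi=r$, this is justified by smoothing $\Psi$ at the origin.

Since $(rK)''=r\Delta_vK$, two facts follow. First, \eqref{dual} applies to $\widetilde K_{\psi_\chi}$. Second, $(rK_\psi)''\le Cr$ for $\psi=r$, because the loss term $r\lambda\,(r+s)$ is convex in $r$. For $\psi=r^2$, $K_\psi=-\beta\gamma\langle|u|^3\rangle$ is superharmonic.

For $j=1,2$, choose $c_j>0$ such that $\psi_j=-c_jr^j$ satisfies $\T\psi_j=r^j$. The bounds just obtained give
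\[
\mathcal K_s\psi_j\le\lambda r^j+E_j,\qquad E_1=C(r^2+rs),\qquad E_2=Crs^2 .
\]

\emph{Step 2: the equation for $W$.} Let $h=g_1-g_2$ and $\bar\nu=\int\lambda(\cdot,s)\,d\bar g(s)$. Testing \eqref{drift} with $\psi_\chi$ gives, in the sense of distributions,
\begin{equation}\label{eqW}
\partial_\tau W+c\,m_1(\bar g)\,\partial_R(RW)+\bar\nu W=\int\Sigma_s\,d\bar g(s),
\end{equation}
where $\langle\Sigma_s,\chi\rangle=\int\widetilde K_{\psi_\chi}dh+\int\lambda(\cdot,s)\chi W\,dr$. For $s>0$, \eqref{dual} shows that $\langle\Sigma_s,\chi\rangle=\int W\,\mathcal K_s\psi_\chi\,dr$. If $0\le\chi\le R^j$, Lemma \ref{lemPos} gives $0\le\mathcal K_s\psi_\chi\le\mathcal K_s\psi_j$. Hence
\[
\pm\langle\Sigma_s,\chi\rangle\le\int W_\pm\,(\lambda r^j+E_j)\,dr .
\]
Both sides are continuous in $s$, so this also holds for $s=0$. Thus $\Sigma_s$ is a measure on $(0,\infty)$, and the right side bounds $\int R^j\,d(\Sigma_s)_\pm$.

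\emph{Step 3: Kato's inequality.} Mollify \eqref{eqW} in the variable $\log R$. This commutes with the transport term, and the commutator with $\bar\nu$ tends to zero in $L^1_{loc}$. Multiply by the indicator of the set where the mollified $W$ is positive, and by a cut-off of $R^j$. Removing the mollification and then the cut-off, we find
\[
N_j'\le jc\,m_1(\bar g)N_j-\int\bar\nu\,W_+r^jdr+\iint W_+(\lambda r^j+E_j)\,dr\,d\bar g(s).
\]
The terms containing $\bar\nu$ and $\lambda$ cancel, which leaves \eqref{N}. The last assertion follows from Gronwall's lemma.
\end{proof}

\subsection{Trend to Self-similarity and Anomalous Cooling}\label{subConv}

Below, $\delta\in(0,1)$ may decrease from line to line but does not depend on $f$.

\emph{Step 1: approximate barriers.} For large $T$ and $L$, put $g^T(\tau)=D_Tg(T\tau)$. We apply Proposition \ref{propComp} to the two pairs
\[
(g_1,g_2)=\big(g^T(1+\cdot),\,\Gamma(L+\cdot)\big)\qquad\text{and}\qquad(g_1,g_2)=\big(\Gamma(1+\cdot),\,g^T(L+\cdot)\big).
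\]
Use Lemma \ref{lemApriori}, \eqref{gcool}, Theorem \ref{thmMM} and the inequality $t/\Lambda(t)\le\tau(t)$. In both cases $m_k(g_2(0))\le C_kL^{-k}$ for every $k$. Also $g_1(0)$ is the sum of a measure of mass at most $CT^{-1/2}$ and a measure for which $\int|v|^{-1}\le C$. By Jensen's inequality, and because $\phi_R$ is maximal on $[0,R]$,
\[
W(0,R)\le\frac{CT^{-1/2}}R+C-\frac1{R+C/L},\qquad W(0,R)\le\frac2R\,g_2\big(0,\{r>R\}\big)\le\frac{C_k}{L^kR^{k+1}} .
\]
We use the first bound below a small fixed radius and the second above it. For $k\ge3$, the quantity $N=N_1+(1+\tau)N_2$ then satisfies $N(0)\le C_k(T^{-1/2}+L^{-k})$.

\emph{Step 2: convergence of $g$.} Since $m_2(\bar g)\le C(1+\tau)^{-2}$ with $C$ depending only on $e$, \eqref{N} gives $N'\le n_eN/(1+\tau)$ for some integer $n_e$ depending only on $e$. We evaluate at $\tau=L^2-1$ for the first pair, and at $\tau=L^2-L$ for the second. This compares $g^T(L^2)$ from both sides with $\Gamma(L^2\pm(L-1))$.

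The norm $\|h\|=\int|U_h|R\,dR$ satisfies $\|D_Vh\|=V\|h\|$ and $\|D_VG-G\|=\frac12|V-1|\,m_1(G)$. Dilating by $L^2$ and using \eqref{UW}, we obtain for $S=TL^2$
\[
\|D_Sg(S)-\Gamma(1)\|\le C_kL^{2n_e+2}\big(T^{-1/2}+L^{-k}\big)+CL^{-1}.
\]
With $k=2n_e+3$ and $T=L^{2k}$, the right side is $O(S^{-1/(2k+2)})$. By \eqref{gcool}, this means that
\[
\|D_{V_1}f(t)-G\|=O(t^{-\delta}),\qquad V_1=\zeta\,\tau(t)\Lambda(t).
\]

\emph{Step 3: the scale.} Let $d_1$ be the Kantorovich distance between speed laws. Given a $1$-Lipschitz $\psi$, mollify $\psi(\min(r,1/\varepsilon))$ at scale $\varepsilon$ and apply \eqref{dual}. This bounds $d_1(D_{V_1}f,G)$ by $C\varepsilon+C\varepsilon^{-2}\|D_{V_1}f-G\|$, so $d_1(D_{V_1}f,G)=O(t^{-\delta})$.

All moments of $D_{V_1}f$ are bounded. Hence its energy and its integral $\iint|u|^3$ also converge at an algebraic rate. By \eqref{energy} and scale invariance,
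\begin{equation}\label{rate}
\frac d{dt}\E(f)^{-1/2}=\frac{\beta\gamma}4\,\E(f)^{-3/2}\iint|u|^3df\,df_*=\E(G)^{-1/2}+O(t^{-\delta}).
\end{equation}
So $t^2\E(f)$ and $V_1^2\E(f)$ both equal $\E(G)+O(t^{-\delta})$. It follows that $d_1(D_Vf,G)=O(t^{-\delta})$ for any $V=t\,(1+O(t^{-\delta}))$.

If $\widetilde G$ is any isotropic profile, apply this to the solution $D_{1/(t_0+t)}\widetilde G$, where $t_0^2=\E(\widetilde G)$. We get $\widetilde G=G$, which proves (i).

\emph{Step 4: strong convergence.} By Lemma \ref{lemApriori}, up to a mass $O(t^{-1/2})$, the measure $D_Vf$ has a speed density of uniformly bounded variation. Its limit $G$ therefore has a speed density of bounded variation too. Mollifying both at scale $\varepsilon$ gives
\[
\|D_Vf-G\|_{TV}\le C\big(\varepsilon+\varepsilon^{-1}d_1(D_Vf,G)+t^{-1/2}\big),
\]
which is $O(t^{-\delta})$ for $\varepsilon=d_1^{1/2}$. This proves (ii) and (iii) for $a=0$.

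\emph{Step 5: anomalous gases.} For $a>0$, all of the above holds in the time $t'$ of Section \ref{secCool}, and $1+t'\asymp y:=\E(f)^{-1/2}$. Thus \eqref{rate} becomes
\[
y^{-2a}\,\frac{dy}{dt}=k_e+O(y^{-\delta}).
\]
We integrate from a fixed time to $t$ if $a\le1/2$, and from $t$ to $T_c$ if $a>1/2$, estimating the error with Theorem \ref{thmCool}. For $a=1/2$ the error is integrable, which produces the constant $C_f$. This gives (ii). Then $V=(\E(G)/\E_*)^{1/2}$ equals $t'(1+O(t'^{-\delta}))$. Since dilations preserve the total variation, Step 4 gives (iii).\qed

\section*{Summary and Perspectives}

The order of the cooling rate follows from finite energy alone, for every restitution coefficient. For isotropic hard spheres in dimension three, the whole distribution approaches a unique profile. In particular, no bifurcation occurs among isotropic profiles as $e$ decreases from $1$ to $0$.

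We have not shown that a strongly inelastic gas becomes isotropic, so the conjecture remains open for anisotropic data. The optimal exponent in Theorem \ref{thmMain} is also open. Other dimensions, other cross sections and variable restitution coefficients would require new estimates on the kernel $\Theta$.

\appendix
\section{A Known Result on Self-similar Profiles}

We use the following special case of a theorem of Mischler and Mouhot. The value $e=0$ is allowed in dimension three, as they state just before their theorem.

\begin{theorem}[\cite{MM06}, Theorem 1.1]\label{thmMM}
Assume \eqref{HS} and $e\in[0,1)$. There is a smooth, radially symmetric probability density $G$ such that $Q_e(G,G)=\nabla\cdot(vG)$ and $G(v)\le A_1\exp(-A_2|v|)$ for some $A_1,A_2>0$.
\end{theorem}

\begin{thebibliography}{99}\small
\bibitem{ABCLT} R. Alonso, V. Bagland, J. A. Ca\~nizo, B. Lods and S. Throm, \emph{One-dimensional inelastic Boltzmann equation: stability and uniqueness of self-similar $L^1$-profiles for moderately hard potentials}, arXiv:2408.04069.
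\bibitem{ABCL} R. Alonso, V. Bagland, Y. Cheng and B. Lods, \emph{One dimensional dissipative Boltzmann equation: measure solutions, cooling rate and self-similar profile}, arXiv:1505.07207.
\bibitem{AL10} R. Alonso and B. Lods, \emph{Free cooling and high-energy tails of granular gases with variable restitution coefficient}, SIAM J. Math. Anal. 42 (2010).
\bibitem{AL13} R. Alonso and B. Lods, \emph{Two proofs of Haff's law for dissipative gases: the use of entropy and the weakly inelastic regime}, arXiv:1104.4877.
\bibitem{BCT} A. V. Bobylev, C. Cercignani and G. Toscani, \emph{Proof of an asymptotic property of self-similar solutions of the Boltzmann equation for granular materials}, J. Stat. Phys. 111 (2003).
\bibitem{BGP} A. V. Bobylev, I. M. Gamba and V. Panferov, \emph{Moment inequalities and high-energy tails for Boltzmann equations with inelastic interactions}, J. Stat. Phys. 116 (2004).
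\bibitem{EB} M. H. Ernst and R. Brito, \emph{Scaling solutions of inelastic Boltzmann equations with over-populated high energy tails}, J. Stat. Phys. 109 (2002).
\bibitem{FK} A. Friedman and S. Kamin, \emph{The asymptotic behavior of gas in an $n$-dimensional porous medium}, Trans. Amer. Math. Soc. 262 (1980).
\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{Haff} P. K. Haff, \emph{Grain flow as a fluid-mechanical phenomenon}, J. Fluid Mech. 134 (1983).
\bibitem{MP} Ph. A. Martin and J. Piasecki, \emph{Thermalization of a particle by dissipative collisions}, Europhys. Lett. 46 (1999).
\bibitem{MM06} S. Mischler and C. Mouhot, \emph{Cooling process for inelastic Boltzmann equations for hard spheres, Part II: Self-similar solutions and tail behavior}, J. Stat. Phys. 124 (2006); arXiv:math/0607536.
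\bibitem{MM09} S. Mischler and C. Mouhot, \emph{Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres}, Comm. Math. Phys. 288 (2009); arXiv:math/0701449.
\bibitem{MMR} S. Mischler, C. Mouhot and M. Rodriguez Ricard, \emph{Cooling process for inelastic Boltzmann equations for hard spheres, Part I: The Cauchy problem}, J. Stat. Phys. 124 (2006).
\bibitem{Rey} T. Rey, \emph{Blow up analysis for anomalous granular gases}, arXiv:1104.5134.
\end{thebibliography}

\end{document}
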